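\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathsf T}
\newcommand{\Ot}{\widetilde O}
\newcommand{\step}[1]{\item[\normalfont\emph{Step} #1.]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sech}{sech}

\title{Principal Invariant Subspaces of Sparse Matrices\\ in Nearly Quadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

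\begin{document}
\maketitle

\begin{abstract}
A randomized algorithm is given for computing any $k$ consecutive eigenvalues, with orthonormal eigenvectors, of a real symmetric $n$-by-$n$ matrix having $m\ge n$ nonzero entries. No spectral gap or initial estimate is assumed, the cost is counted in bit operations, and the accuracy $\epsilon$ enters only through powers of $\log(n/\epsilon)$. Up to such powers, the eigenvalues cost $mn+nk^{\omega-1}$ and the eigenvectors cost $mn+n(nk)^{(\omega-1)/2}$, where $\omega$ is any admissible exponent for matrix multiplication. With the best current exponent, almost $n^{4/5}$ eigenvalues or almost $n^{3/5}$ eigenvectors are therefore obtained for the price of $n$ matrix-vector multiplications. This is the bound of the Lanczos method in exact arithmetic. It is also shown that almost $n^{3/5}$ linear systems with a common sparse matrix can be solved in the time that Kelner's recent algorithm needs for one. The proofs use a small random Toeplitz perturbation that gives the inverse matrix rank one modulo the integers. The results are applied to the generalized Rayleigh quotient on the Stiefel manifold.
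\end{abstract}

\section{Introduction}

Large symmetric matrices are usually cheap to apply to a vector and expensive to factor. In signal processing, mechanics, and statistics one typically wants only part of the spectrum of such a matrix, most often the $k$ largest eigenvalues and the subspace spanned by their eigenvectors. A good algorithm for this task should exploit both the sparsity of the matrix and the smallness of $k$. It should also be insensitive to the spacing of the eigenvalues, which is rarely known in advance.

Smith (1993) treats the problem as the maximization of the generalized Rayleigh quotient $\tr X^\T\!AXN$ over $n$-by-$k$ matrices $X$ with orthonormal columns, where $N$ is diagonal. One step of his Riemannian conjugate gradient method takes $O(k)$ products with $A$ and $O(nk^2)$ further operations. The method is designed to retain the main attraction of the classical conjugate gradient method, a rate of convergence governed by the dimension of the problem. This approach grew into the subject of optimization on matrix manifolds (Edelman, Arias \& Smith 1998; Absil, Mahony \& Sepulchre 2008). Smith's superlinear estimate, however, holds near a nondegenerate maximum and in exact arithmetic. It does not bound the total work needed to find the subspace on a finite machine.

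Exact arithmetic suggests what that bound should be. If $A$ has $m$ nonzero entries, the Lanczos method terminates after at most $n$ steps, or $O(mn)$ operations. No method based on matrix-vector products with a general real matrix can use $o(n)$ of them to find even the largest eigenvalue to high accuracy (Braverman et al.\ 2020). Rounding errors destroy the termination property (Greenbaum 1989). It can be restored by reorthogonalization (Parlett \& Scott 1979), but this may cost $n^3$ operations. One may instead stop early, in which case block Krylov methods need about $k/\sqrt\epsilon$ products for accuracy $\epsilon$ (Musco \& Musco 2015). Or one may ignore sparsity and diagonalize $A$ in about $n^\omega$ bit operations (Banks et al.\ 2023; Shah 2025).

For linear systems the corresponding question has a recent answer. Peng and Vempala (2021) first broke the $n^\omega$ bound, and Nie (2022) lowered their exponent to $3-1/(\omega-1)$ when $m=O(n)$. Kelner (2026) then showed that one system can be solved in $mn$ bit operations, up to logarithmic factors. An invariant subspace of dimension $k$ calls for at least $k$ right hand sides, so inserting his solver into inverse subspace iteration costs $kmn$. Over a finite field many right hand sides can share the work of one (Eberly et al.\ 2007), but the block Krylov bases used there lose too many digits over the real numbers.

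This paper removes the factor $k$. Any $k$ consecutive eigenvalues, and the corresponding eigenvectors, are computed in
\[
\Ot\bigl(mn+nk^{\omega-1}\bigr)\qquad\text{and}\qquad \Ot\bigl(mn+n(nk)^{(\omega-1)/2}\bigr)
\]
bit operations, respectively, where $\Ot$ hides powers of $\log(n/\epsilon)$. With classical matrix multiplication the first bound is $\Ot(mn+nk^2)$, the cost of $n$ matrix-vector products and one step of Smith's method. With fast multiplication both bounds are $\Ot(mn)$ for a polynomial range of $k$. For example, let $m=O(n)$, $k=\sqrt n$, and $\epsilon=n^{-3}$, and let $\omega$ approach $9/4$. The exponents of $n$ are then $3$ for the block Krylov eigensolver, $5/2$ for repeated use of Kelner's solver, $9/4$ for dense diagonalization, and $11/5$ for a single call of the Peng--Vempala solver. The exponent obtained here is $2$. The same exponent for all $n$ eigenvalues is not reached.

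The idea is to replace a shifted copy of $A$ by a nearby multiple of an integer matrix $M$ for which the finite group $\Z^n/M\Z^n$ is cyclic. Two exact solutions, one with $M$ and one with $M^\T$, then determine all of $M^{-1}$. Blocks of $M^{-1}$ are read from the digits of these two solutions by matrix multiplication.

Section~\ref{sec:prelim} states the problem and reviews the lifting method of Dixon (1982). Section~\ref{sec:cyclic} shows that a random Toeplitz perturbation makes the group cyclic. Section~\ref{sec:inverse} gives the algorithms for submatrices of the inverse and for many right hand sides. For one right hand side the result of that section is Kelner's theorem. No credit is claimed for this case, or for the observation that a small real perturbation makes the modular solves in Dixon's method trivial. Section~\ref{sec:eig} solves the eigenvalue problem, and Section~\ref{sec:appl} returns to the generalized Rayleigh quotient.

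\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge2$, $0<\epsilon<1$, and $L=\lceil\log_2(n/\epsilon)\rceil$, so that $L\ge2$. The notation $\Ot$ hides factors $L^{O(1)}$. An event has \emph{high probability} if its failure probability can be made smaller than $2^{-cL}$ for any fixed $c$. The symbol $\|\cdot\|$ denotes the Euclidean norm or its operator norm.

\begin{definition}
A number is \emph{short} if it is a dyadic rational with $O(L)$ bits before and after the binary point. A vector or matrix is short if its entries are. A short $n$-by-$n$ matrix has \emph{cost} $m$, where $m\ge n$, if it and its transpose can be multiplied exactly by a short vector in $\Ot(m)$ bit operations.
\end{definition}

A short matrix with $m$ nonzero entries has cost $m$. A short Toeplitz matrix has cost $n$, by fast integer multiplication. Any sparse real matrix of norm at most one can be rounded to a short matrix with error $\epsilon$, so shortness is no restriction in the following problem.

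\begin{problem}\label{prob}
Let $A$ be a real symmetric matrix of cost $m$ with $\|A\|\le1$ and eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Given $j\ge0$ and $k\ge1$ with $j+k\le n$, compute
\begin{itemize}
\item[(a)] numbers $\hat\lambda_1,\dots,\hat\lambda_k$ such that $|\hat\lambda_i-\lambda_{j+i}|\le\epsilon$;
\item[(b)] a real $n$-by-$k$ matrix $X$ such that $\|X^\T X-I\|\le\epsilon$ and $\|AX-X\hat\Lambda\|\le\epsilon$, where $\hat\Lambda=\diag(\hat\lambda_1,\dots,\hat\lambda_k)$.
\end{itemize}
\end{problem}

\subsection*{Integer arithmetic}

Fix a number $\omega\le3$ strictly larger than the exponent of matrix multiplication over the complex numbers. That exponent is the same over the rationals (Sch\"onhage 1981), so two short $r$-by-$r$ matrices can be multiplied exactly in $\Ot(r^\omega)$ bit operations. One may take $\omega=3$ and use the classical algorithm, or $\omega=2.372$ (Alman et al.\ 2025), or, by a recent preprint (OpenAI 2026), any $\omega>9/4$. A product with one dimension $\Ot(n)$ and two dimensions $\Ot(r)$, where $r\le n$, splits into square blocks and costs $\Ot(nr^{\omega-1})$.

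Multiplication, division, modular inversion, and change of radix for integers with $O(nL)$ bits each take $\Ot(n)$ bit operations (von zur Gathen \& Gerhard 2013). The same is true of rational reconstruction (Wang \& Pan 2003). This operation recovers a reduced fraction from its residue modulo $K$, provided that the denominator is prime to $K$ and that both numerator and denominator are smaller than $\sqrt{K/2}$ in absolute value.

\subsection*{Lifting}

Let $M$ be an integer matrix with $M\equiv I\pmod{30}$. The radix $30$ is chosen only to exclude the primes $2$, $3$, and $5$ from a sum in Section~\ref{sec:cyclic}. The integer $\Delta=|\det M|$ is prime to $30$. Thus $M$ is invertible, and the entries of $M^{-1}$ have well-defined residues modulo powers of $30$. The group
\[
G=\Z^n/M\Z^n
\]
has order $\Delta$, and multiplication by $30$ is an automorphism of $G$.

For $r\in\Z^n$ let $\bar r\in\{0,\dots,29\}^n$ be its residue modulo $30$, and define the integer vector
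\[
\Phi(r)=(r-M\bar r)/30.
\]
One evaluation of $\Phi$ is called a \emph{lifting step}. Writing $r_t=\Phi^t(r)$, we find by induction that
\begin{equation}\label{eq:lift}
M^{-1}r=\sum_{t=0}^{h-1}30^t\,\bar r_t+30^hM^{-1}r_h .
\end{equation}
Hence $h$ lifting steps give $M^{-1}r$ modulo $30^h$. It is also immediate that
\begin{equation}\label{eq:phi}
\Phi(r)=30^{-1}r\ \text{ in }G,\qquad
\|\Phi(r)\|_\infty\le\frac{\|r\|_\infty+29\|M\|_\infty}{30}.
\end{equation}
Thus $\Phi$ divides by $30$ in $G$ while keeping the representatives small.

\subsection*{Three results from the literature}

The following facts are needed only in Section~\ref{sec:eig}.

\begin{proposition}[Minami 1996; Graf \& Vaghi 2007; Combes, Germinet \& Klein 2009]\label{prop:minami}
Let $A$ be any real symmetric $n$-by-$n$ matrix. Let $D$ be diagonal, with independent entries having a common density bounded by $\rho$. The probability that a given interval of length $l$ contains two or more eigenvalues of $A+D$ is at most $(\pi\rho nl)^2$.
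\end{proposition}

\begin{proposition}[Tropp 2012]\label{prop:chernoff}
Let $Y_1,\dots,Y_r$ be independent positive semidefinite $k$-by-$k$ matrices, each with mean $I$ and norm at most $K$. Then $\sum_iY_i\succeq(r/2)I$ except with probability at most $ke^{-r/(8K)}$.
\end{proposition}

\begin{proposition}[Shah 2025; see also Banks et al.\ 2023]\label{prop:dense}
Let $F$ be a short Hermitian matrix of order $r\le n$, and let $\delta=2^{-O(L)}$. In $\Ot(r^\omega)$ bit operations one can compute, with high probability, a matrix $U$ and a real diagonal matrix $D$ such that $\|U^*U-I\|\le\delta$ and $\|F-UDU^*\|\le\delta$.
\end{proposition}

\section{Matrices whose inverse has rank one modulo the integers}\label{sec:cyclic}

The denominator of the solution of a random integer system is a standard source of information about the group $G$ (Abbott, Bronstein \& Mulders 1999; Eberly, Giesbrecht \& Villard 2000). We need the most favorable case.

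\begin{definition}
Two vectors $u,v\in\Z^n$ form a \emph{cyclic pair} for $M$ if the fraction $u^\T M^{-1}v$ has denominator $\Delta$ in lowest terms.
\end{definition}

For any $u$ and $v$, the vectors $\xi=\Delta M^{-1}v$ and $\eta=\Delta M^{-\T}u$ and the number $\gamma=\Delta\,u^\T M^{-1}v$ are integral. The pair is cyclic exactly when $\gamma$ is prime to $\Delta$. The next statement is the cyclic case of the outer product adjoint formula of Storjohann (2015).

\begin{proposition}\label{prop:rankone}
Let $(u,v)$ be a cyclic pair. For $b\in\Z^n$ put $\beta(b)=\gamma^{-1}\eta^\T b\bmod\Delta$. Then $b=\beta(b)v$ in $G$. In particular,
\begin{equation}\label{eq:rankone}
(M^{-1})_{ij}\equiv\xi_i\,\beta(e_j)/\Delta\pmod 1 .
\end{equation}
\end{proposition}

\begin{proof}
Because $\eta^\T M=\Delta u^\T$, the map $b\mapsto\eta^\T b$ induces a homomorphism from $G$ to $\Z/\Delta\Z$. It sends $v$ to the unit $\gamma$, so it is onto. Both groups have order $\Delta$, so it is an isomorphism. The vectors $b$ and $\beta(b)v$ have the same image and are therefore equal in $G$. Hence $M^{-1}(b-\beta(b)v)$ is integral, which gives~\eqref{eq:rankone} when $b=e_j$.
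\end{proof}

The group of a sparse matrix may be far from cyclic. Random diagonal perturbations do not help, since a random diagonal matrix has corank near $n/7$ modulo $7$. A dense perturbation would make the matrix-vector products too expensive. A Toeplitz perturbation avoids both difficulties. Toeplitz matrices are familiar preconditioners over a single field (Kaltofen \& Saunders 1991); here one matrix with small entries must serve for all primes at once.

\begin{theorem}\label{th:cyclic}
Let $C$ be an integer $n$-by-$n$ matrix, and let $Q$ be an integer such that
\[
Q\ge8000\,n^4\ell,\qquad \ell=\log_2\bigl(64(\|C\|+nQ)\bigr).
\]
Choose the $2n-1$ parameters of the Toeplitz matrix $T=(t_{i-j})$ and the entries of $u$ and $v$ independently and uniformly from $\{0,\dots,Q-1\}$. Then $(u,v)$ is a cyclic pair for $M=I+30(C+T)$ with probability at least $3/4$.
\end{theorem}

\begin{proof}
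Call a prime $q$ \emph{bad} if it divides both $\Delta$ and $\gamma=\pm u^\T\adj(M)v$. We must show that a bad prime exists with probability at most $1/4$. A bad prime is at least $7$, and $M$ is singular modulo it. If the corank of $M$ modulo $q$ is one, then $\adj(M)\equiv xy^\T$ with $x$ and $y$ nonzero modulo $q$, and $q$ is bad only if $u^\T x\equiv0$ or $y^\T v\equiv0$.

Each of the $4n-1$ random integers falls in a given class modulo $q$ with probability at most $1/q+1/Q$. Put $P_0=Q/(40n)$.

\medskip\noindent\emph{Case I. $7\le q\le P_0$.}
The probability of any event determined by the residues is at most $(1+1/(40n))^{4n}\le e^{1/10}$ times its probability under the uniform distribution modulo $q$. We compute under the uniform distribution.

Let $x\ne0$, and let $x_j$ be its first nonzero entry. The $i$th entry of $Tx$ is $t_{i-j}x_j$ plus a combination of parameters with smaller indices. The linear map $T\mapsto Tx$ is therefore onto, and $Mx$ is uniformly distributed. It follows that the expected number of nonzero vectors in the kernel of $M$ is less than one. If $p_1$ is the probability of corank one and $p_2$ that of corank at least two, then
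\[
(q-1)p_1+(q^2-1)p_2\le1 .
\]
Thus $q$ is bad with probability at most $(2/q)p_1+p_2\le2/(q(q-1))$. Summing over all odd integers $q\ge7$, we see that the primes of this case contribute at most
\[
e^{1/10}\sum_{q\ge7,\ q\text{ odd}}\frac2{q(q-1)}
\le e^{1/10}\sum_{i\ge6}\frac1{i(i-1)}=\frac{e^{1/10}}5<0.222 .
\]

\noindent\emph{Case II. $q>P_0$.}
Now each residue class has probability at most $2/P_0$. Write $T=T'+t_0I$, and let $\Gamma$ be the discriminant of the characteristic polynomial of $C+T'$. This is a polynomial of degree at most $n(n-1)$ in the parameters of $T'$. Its homogeneous part of that degree is the discriminant for $T'$ alone, which does not vanish when $T'$ is the cyclic shift. By the Schwartz--Zippel lemma, $\Gamma=0$ with probability at most $n^2/Q$.

Fix $T'$ with $\Gamma\ne0$. Then $|\Gamma|\le(2\|C+T'\|)^{n(n-1)}\le2^{n^2\ell}$, so at most $n^2\ell$ primes divide $\Gamma$, and they do not depend on $t_0$. If $M$ has corank at least two modulo $q$, then $C+T'$ has a multiple eigenvalue modulo $q$, so $q$ is one of these primes. For each of them, $\det M$ is a polynomial in $t_0$ of degree $n$ with leading coefficient $30^n$. It vanishes modulo $q$ with probability at most $2n/P_0$. Hence corank at least two occurs for some $q>P_0$ with probability at most $2n^3\ell/P_0$.

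Finally fix $T$. Because $\|M\|\le2^\ell$, at most $n\ell$ primes divide $\Delta$. Each prime $q>P_0$ of corank one is bad with probability at most $4/P_0$ over the choice of $u$ and $v$. The total contribution of this case is at most
\[
\frac{n^2}Q+\frac{2n^3\ell+4n\ell}{P_0}\le\frac{4n^3\ell}{P_0}\le0.02 .
\]
The two cases together give less than $1/4$.
\end{proof}

\section{Blocks of the inverse}\label{sec:inverse}

In this section $H$ is a real matrix of cost $m$, not necessarily symmetric, with $\|H^{-1}\|\le2^{O(L)}$. We are given a tolerance $\delta=2^{-O(L)}$, an integer $k\le n$, and, when linear systems are to be solved, a short $n$-by-$k$ matrix $B$. Choose an integer $a\ge2$ with $a=O(L)$ such that $2^aH$ and $2^aB$ are integral and
\[
n,\ \|H\|,\ \|H^{-1}\|,\ \|B\|,\ 1/\delta\ \le\ 2^a .
\]
No attempt is made to optimize the numerical constants below. A \emph{least residue} is a residue of least absolute value.

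\begin{algorithm}[Preparation]\label{al:prep}\leavevmode
\begin{description}
\step0 Set $Q=2^{16a}$ and $\sigma=30\cdot2^{24a}$. Draw $T$, $u$, and $v$ as in Theorem~\ref{th:cyclic}, and let $M=I+30T+\sigma H$. Set $h=15a$ and $d=\lceil\sqrt{n/k}\,\rceil$. Let $R=sd$ be the least multiple of $d$ that is at least $50na$.
\step1 Lift $v$ with $M$ and $u$ with $M^\T$ for $R$ steps, obtaining $v_t$ and $u_t$ for $0\le t\le R$.
\step2 Form $M^{-1}v$ and $M^{-\T}u$ modulo $30^R$ by Equation~\eqref{eq:lift}. Reconstruct the reduced fraction $u^\T M^{-1}v$, and take its numerator and denominator as $\gamma$ and $\Delta$. Let $\xi$ and $\eta$ be the least residues of $\Delta M^{-1}v$ and $\Delta M^{-\T}u$.
\end{description}
\end{algorithm}

Equation~\eqref{eq:rankone} now gives each entry of $M^{-1}$ by one multiplication of long integers. Only the leading digits of the fractional part are wanted, and they can be obtained from an inner product of two sequences of small numbers. This allows many entries to be computed together.

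\begin{algorithm}[Submatrix of the inverse]\label{al:block}
Let $\mathcal I$ and $\mathcal J$ be the row and column indices.
\begin{description}
\step1 For $j\in\mathcal J$ compute $\beta(e_j)=\gamma^{-1}\eta_j\bmod\Delta$ and its digits, $\beta(e_j)=\sum_{t<R}\beta_{tj}30^t$.
\step2 For $i\in\mathcal I$ compute the first $R+h$ digits in radix $30$ of the fractional part of $\xi_i/\Delta$. For $0\le t<R$, let $\alpha_{it}\in[0,1)$ be the number formed from digits $t+1$ through $t+h$.
\step3 Multiply the matrices $(\alpha_{it})$ and $(\beta_{tj})$. Subtract from each entry the nearest integer, and multiply by $\sigma$.
\end{description}
\end{algorithm}

Complete solution vectors are obtained differently. Given a large integer vector $b$, we look for a small vector $w$ that equals $b$ in $G$. Then $M^{-1}(b-w)$ is close to $M^{-1}b$. It is also integral, so a few lifting steps determine it. Because $v_t=30^{-t}v$ in $G$, a suitable $w$ is a combination of the $v_t$ whose coefficients are the digits of a single number. We evaluate such a combination from every $d$th vector and fill in the rest by Horner's rule, as Paterson and Stockmeyer (1973) do for polynomials.

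\begin{algorithm}[Many right hand sides]\label{al:solve}
Carry out the following steps simultaneously for all columns $b$ of the integer matrix $2^{38a}\sigma B$.
\begin{description}
\step1 Lift $b$ for $d+h$ steps. Compute $u_{id}^\T\bar b_t$ for $0\le i\le s$ and $0\le t<d+h$.
\step2 For $0\le i<s$ let $z_i$ be the least residue modulo $30^{d+h}$ of
\[
\bigl(u_{id}-30^du_{(i+1)d}\bigr)^\T\sum_{t<d+h}30^t\,\bar b_t .
\]
Let $z$ be the least residue of $\Delta\sum_i30^{id}z_i$ modulo $30^R$.
\step3 Write $30^R\gamma^{-1}z\bmod\Delta$ as $\sum_{t=1}^Rc_t30^{R-t}$ with digits $0\le c_t\le29$. Compute
\[
f_t=\sum_{i=0}^{s-1}c_{id+t}\,v_{id},\qquad t=1,\dots,d.
\]
\step4 Set $w_{d+1}=0$, and set $w_t=\Phi(f_t+w_{t+1})$ for $t=d,\dots,1$.
\step5 Lift $b-w_1$ for $h$ steps, and let $x$ be the least residue of $M^{-1}(b-w_1)$ modulo $30^h$. Return $2^{-38a}x$.
\end{description}
\end{algorithm}

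\begin{theorem}\label{th:inverse}
With high probability, each of the following can be computed with entrywise error at most $\delta$ in the stated number of bit operations:
\begin{itemize}
\item[\rm(i)] the diagonal of $H^{-1}$, in $\Ot(mn)$;
\item[\rm(ii)] any $k$-by-$k$ submatrix of $H^{-1}$, in $\Ot(mn+nk^{\omega-1})$;
\item[\rm(iii)] the matrix $H^{-1}B$, in $\Ot\bigl(mn+n(nk)^{(\omega-1)/2}\bigr)$.
\end{itemize}
The matrix $H$ is used only in $\Ot(n)$ products of $H$ or $H^\T$ with short vectors.
\end{theorem}

\begin{proof}
\emph{The perturbation.} We have $M=\sigma(H+E)$ with $\|E\|\le(1+30nQ)/\sigma\le2^{1-7a}$. Hence $\|(H+E)^{-1}\|\le2^{a+1}$, and
\begin{equation}\label{eq:pert}
\|M^{-1}\|<\tfrac14,\qquad\|\sigma M^{-1}-H^{-1}\|\le2^{2-5a}\le2^{-4a}.
\end{equation}
Theorem~\ref{th:cyclic} applies with $C=2^{24a}H$, because $\ell\le29a$ and $8000n^4\ell\le2^{16a}$. Thus $(u,v)$ is cyclic with probability at least $3/4$. Assume for now that it is.

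\emph{The preparation.} We have $\Delta\le2^{29na}$ and $\|u\|,\|v\|\le2^{17a}$. Every vector $b$ in Algorithm~\ref{al:solve} satisfies $\|b\|\le2^{66a}$. By~\eqref{eq:pert}, the numbers $\gamma$, $\xi_i$, $\eta_i$, and $\eta^\T b$ are at most $2^{71na}$ in absolute value. Since $30^R>2^{245na}$, Algorithm~\ref{al:prep} finds $\gamma$, $\Delta$, $\xi$, and $\eta$ correctly.

Put $W=2^{30a}$, which bounds $Q$, $\|M\|_\infty$, and $\|M^\T\|_\infty$. By~\eqref{eq:phi}, all entries of the $u_t$ and $v_t$ are bounded by $W$, so a lifting step costs $\Ot(m)$. The preparation consists of $2R$ such steps and $O(n)$ operations on integers with $O(nL)$ bits. Its cost is $\Ot(mn)$. For later use, note that $R\le51na\le2^{5a}$, $\sigma\le2^{27a}$, and $30^h>2^{73a}$.

\emph{Parts {\rm(i)} and {\rm(ii)}.} The number $\alpha_{it}$ is within $30^{-h}$ of the fractional part of $30^t\xi_i/\Delta$. By Equation~\eqref{eq:rankone}, $\sum_t\alpha_{it}\beta_{tj}$ equals $(M^{-1})_{ij}$ plus an integer, with an error of at most $29R\cdot30^{-h}\le2^{-65a}$. Because $|(M^{-1})_{ij}|<1/4$, Step~3 of Algorithm~\ref{al:block} subtracts the correct integer. Its output is within $2^{-38a}$ of $\sigma(M^{-1})_{ij}$.

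Steps 1 and 2 cost $\Ot(n)$ per index. After scaling by $30^h$, Step~3 multiplies short integer matrices of sizes $k$-by-$R$ and $R$-by-$k$, at a cost of $\Ot(nk^{\omega-1})$. The diagonal is obtained from $n$ submatrices of order one, with a common preparation.

\emph{Part {\rm(iii)}.} Let $y_i=\sum_{t<d}30^t\,\bar u_{id+t}$. Equation~\eqref{eq:lift} for $M^\T$ gives
\[
y_i=M^{-\T}\bigl(u_{id}-30^du_{(i+1)d}\bigr),\qquad
\sum_{i<s}30^{id}y_i\equiv M^{-\T}u\pmod{30^R}.
\]
The first identity and Equation~\eqref{eq:lift} for $b$ show that $z_i\equiv y_i^\T b$ modulo $30^{d+h}$. Since $|y_i^\T b|\le30^d\|b\|_1<30^{d+h}/2$, we have $z_i=y_i^\T b$. The second identity then shows that $z=\eta^\T b$.

By~\eqref{eq:phi} and Proposition~\ref{prop:rankone}, the following equalities hold in $G$:
\[
w_1=\sum_{t=1}^d30^{-t}f_t=\sum_{t=1}^Rc_t30^{-t}v=\beta(b)v=b .
\]
Moreover $\|f_t\|_\infty\le29sW$, so downward induction with~\eqref{eq:phi} gives $\|w_t\|_\infty\le2sW$. Therefore $M^{-1}(b-w_1)$ is an integer vector whose distance from $M^{-1}b$ is at most $\|w_1\|/4\le2^{36a}$. Its entries are smaller than $30^h/2$ in absolute value, so it is the vector $x$ of Step~5. The output is thus within $2^{-2a}$ of the corresponding column of $\sigma M^{-1}B$.

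For all $k$ columns together, the inner products of Step~1 form the product of an $(s+1)$-by-$n$ matrix and an $n$-by-$k(d+h)$ matrix. The vectors $f_t$ form the product of an $n$-by-$s$ matrix and an $s$-by-$kd$ matrix. All entries are short, and both $s$ and $k(d+h)$ are $\Ot(\sqrt{nk})$. These products therefore cost $\Ot\bigl(n(nk)^{(\omega-1)/2}\bigr)$. There are $2k(d+h)=\Ot(n)$ further lifting steps, all on short vectors. The remaining arithmetic costs $\Ot(n)$ per column.

\emph{Amplification.} Round all outputs to multiples of $2^{-2a}$. By~\eqref{eq:pert}, a trial with a cyclic pair has total error at most $2^{-3a}+2\cdot2^{-2a}\le\delta$. Let a trial return zero if a step is undefined or the time bound is exceeded. Perform $O(L)$ independent trials and take entrywise medians. With high probability more than half of the trials have a cyclic pair, and then every median has error at most $\delta$.
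\end{proof}

\section{The symmetric eigenvalue problem}\label{sec:eig}

We now reduce Problem~\ref{prob} to Theorem~\ref{th:inverse}. Approximating a spectral projector by a sum of resolvents is a standard device (Sakurai \& Sugiura 2003; Polizzi 2009). So are the use of a random perturbation and eigenvalue counts to find a gap (Banks et al.\ 2023; Sobczyk, Mladenovi\'c \& Luisier 2024), and the sampling of rows by their norms (Drineas, Mahoney \& Muthukrishnan 2006). These devices are arranged here so that only $\Ot(1)$ different resolvents occur, and so that the eigenvalues require only their diagonals and small principal submatrices.

\subsection*{Spectral projectors}

The following approximation is an instance of sinc quadrature (Stenger 1993).

\begin{proposition}\label{prop:sign}
For an integer $p\ge1$, put $\zeta=2^{-p}$, $\theta_\nu=e^{\nu/p}$, and
\[
\psi(x)=\frac2{\pi p}\sum_{|\nu|\le2p^2}\frac{\theta_\nu x}{x^2+\theta_\nu^2}.
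\]
Then $|\psi(x)|\le1+\zeta$ for all real $x$, and $|\psi(x)-\sign x|\le\zeta$ whenever $\zeta\le|x|\le1/\zeta$.
\end{proposition}

\begin{proof}
The function $\psi$ is odd, and for $x>0$ it equals $(\pi p)^{-1}\sum\sech(\nu/p-\ln x)$. The Fourier transform of $\sech$ at frequency $y$ is $\pi\sech(\pi y/2)$. By Poisson summation, the corresponding sum over all integers $\nu$ differs from $1$ by at most $2\sum_{i\ge1}\sech(\pi^2pi)\le5e^{-\pi^2p}$. All terms are positive, which proves the first assertion. If $\zeta\le x\le1/\zeta$, then $|\ln x|\le0.7p$, and comparison with an integral bounds the omitted terms by $(4/\pi)e^{-1.3p}$. The two errors sum to less than $2^{-p}$.
\end{proof}

\begin{proposition}\label{prop:filter}
Let $A'$ be symmetric of cost $m$ with $\|A'\|\le2$, let $\tau\in[-2,2]$ be short, and let $p=O(L)$. Define
\[
\Pi_\tau=\tfrac12\bigl(I+\psi(A'-\tau I)\bigr).
\]
With high probability, and with any prescribed error $2^{-O(L)}$, one can compute the diagonal of $\Pi_\tau$, any $k$-by-$k$ submatrices of $\Pi_\tau$ and $A'\Pi_\tau$, and any $k$ columns of $\Pi_\tau$. The costs are those of parts {\rm(i)}, {\rm(ii)}, and {\rm(iii)} of Theorem~\ref{th:inverse}, respectively.
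\end{proposition}

\begin{proof}
Put $S=A'-\tau I$. For $\theta>0$ the matrix
\[
H=\begin{pmatrix}S&\theta I\\ \theta I&-S\end{pmatrix}
\]
satisfies $\|H^{-1}\|\le1/\theta$. The two blocks in the first row of $H^{-1}$ are $S(S^2+\theta^2I)^{-1}$ and $\theta(S^2+\theta^2I)^{-1}$. As $\theta$ runs over the $\theta_\nu$, the matrix $\psi(S)$ is a linear combination of the first blocks, and $S\psi(S)$ is a linear combination of $I$ and the second blocks. There are $O(L^2)$ terms, and all coefficients are $2^{O(L)}$.

Since $e^{-2p}\le\theta_\nu\le e^{2p}$, the $\theta_\nu$ and the coefficients can be rounded to short numbers within the prescribed error. The matrices $H$ then have cost $O(m)$, and Theorem~\ref{th:inverse} applies to each of them. Finally,
\[
A'\Pi_\tau=\tau\Pi_\tau+\tfrac12\bigl(S+S\psi(S)\bigr),
\]
and a $k$-by-$k$ submatrix of $S$ is obtained from $k$ matrix-vector products.
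\end{proof}

\subsection*{The algorithm}

Set $g=2^{-13L}$ and $\alpha=1/(8n^2)$. Let $p$ be a sufficiently large constant multiple of $L$, and let $\zeta=2^{-p}$. Every quantity computed by Proposition~\ref{prop:dense} or~\ref{prop:filter}, and every rounding, is taken to accuracy $\zeta$. Let $\phi$ be the continuous function that vanishes on $(-\infty,0]$, is linear on $[0,\alpha]$, and equals $x^{-1/2}$ on $[\alpha,\infty)$.

\begin{algorithm}[Consecutive eigenvalues and eigenvectors]\label{al:eig}\leavevmode
\begin{description}
\step0 Set $A'=A+D$, where $D$ is diagonal. Its entries are independent, uniform on $[0,2^{-L-2}]$, and rounded down to multiples of $g/2$. Denote the eigenvalues of $A'$ by $\mu_1\ge\dots\ge\mu_n$.
\step1 For each index $i\in\{j,j+1,j+k,j+k+1\}$ that lies between $1$ and $n$, estimate $\mu_i$ by $p+2$ bisections of $[-2,2]$. At the midpoint $\tau$, keep the upper half exactly when the computed value of $\tr\Pi_\tau$ is at least $i-\frac12$.
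\step2 Let $\tau_1$ be the mean of the estimates of $\mu_j$ and $\mu_{j+1}$, or $2$ if $j=0$. Let $\tau_2$ be the mean of the estimates of $\mu_{j+k}$ and $\mu_{j+k+1}$, or $-2$ if $j+k=n$. Write $\Pi=\Pi_{\tau_2}-\Pi_{\tau_1}$.
\step3 Compute the diagonal of $\Pi$ and add $2/n$ to each entry. Draw $r=32L(k+3)$ independent indices with probabilities proportional to these numbers. Let $\mathcal S$ be the set of indices drawn.
\step4 Compute the principal submatrices $\hat F_0$ of $\Pi$ and $\hat F_1$ of $A'\Pi$ on $\mathcal S$. Diagonalize $\hat F_0$ to obtain $\hat Z\approx\phi(\hat F_0)$. Diagonalize $\hat F=\hat Z(\hat F_1+3\hat F_0)\hat Z$, and return its $k$ largest eigenvalues, each diminished by $3$.
\step5 Multiply each of the corresponding eigenvectors by a number of modulus one that makes an entry of largest modulus positive. Let $\hat U$ be the matrix of their real parts. Compute the columns $\hat P$ of $\Pi$ indexed by $\mathcal S$, and return $X=\hat P\hat Z\hat U$.
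\end{description}
The small matrices of Step~4 are replaced by their real symmetric parts as they are formed.
\end{algorithm}

\begin{theorem}\label{th:main}
Algorithm~\ref{al:eig} solves Problem~\ref{prob} with probability at least $1-1/n$. Steps $0$ through $4$, which give the eigenvalues, take
\[
\Ot\bigl(mn+nk^{\omega-1}\bigr)
\]
bit operations. The entire algorithm takes
\[
\Ot\bigl(mn+n(nk)^{(\omega-1)/2}\bigr)
\]
bit operations. The matrix $A$ is used only in $\Ot(n)$ products with short vectors.
\end{theorem}

\begin{proof}
Propositions~\ref{prop:dense} and~\ref{prop:filter} are called $O(L)$ times, with fresh randomness each time. We may arrange that all calls succeed except with probability $2^{-2L}$, and we assume that they do.

\emph{Separation of the eigenvalues.} Consider first $D$ before rounding. The density of its entries is $2^{L+2}$. Two eigenvalues at distance at most $2g$ lie in one of the $2/g$ intervals of length $4g$ that begin at a multiple of $2g$ in $[-2,2)$. By Proposition~\ref{prop:minami}, this happens with probability at most
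\[
(2/g)\bigl(4\pi\,2^{L+2}ng\bigr)^2\le2^{13+4L}g\le2^{-2L}.
\]
Rounding moves each eigenvalue by at most $g/2$. We may therefore assume that $\mu_i-\mu_{i+1}\ge g$ for all $i$. Note that $\|D\|\le\epsilon/8$.

\emph{Bisection.} By Proposition~\ref{prop:sign}, each eigenvalue of $A'$ contributes to $\tr\Pi_\tau$ a number in $[-\zeta,1+\zeta]$. The contribution is within $\zeta$ of $1$ if the eigenvalue is at least $\tau+\zeta$, and within $\zeta$ of $0$ if it is at most $\tau-\zeta$. The computed trace has a further error of at most $n\zeta$, and $2n\zeta<1/2$. Hence the upper half is kept if $\mu_i\ge\tau+\zeta$, and the lower half is kept if $\mu_i\le\tau-\zeta$. Thus $\mu_i$ always lies within $\zeta$ of the current interval, and the final estimate has error at most $2\zeta$.

It follows that $\tau_1$ and $\tau_2$ lie in the intended gaps, at distance at least $g/2-2\zeta\ge\zeta$ from the spectrum of $A'$. Let $\Lambda=\diag(\mu_{j+1},\dots,\mu_{j+k})$, let $V$ contain corresponding orthonormal eigenvectors, and put $P=VV^\T$. Proposition~\ref{prop:sign} gives
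\begin{equation}\label{eq:proj}
\|\Pi-P\|\le\zeta,\qquad\|A'\Pi-V\Lambda V^\T\|\le2\zeta .
\end{equation}

\emph{Sampling.} Let $y_i^\T$ be the $i$th row of $V$, so that $\|y_i\|^2=P_{ii}$. The $i$th weight in Step~3 lies between $P_{ii}+1/n$ and $P_{ii}+3/n$. The weights sum to at most $k+3$, so the sampling probabilities satisfy $q_i\ge(P_{ii}+1/n)/(k+3)$. For a random index $i$, the matrix $y_iy_i^\T/q_i$ has mean $I$ and norm at most $k+3$. By Proposition~\ref{prop:chernoff}, the sum of the $r$ sampled matrices is at least $(r/2)I$, except with probability $ke^{-4L}\le2^{-2L}$.

Let $Y$ consist of the rows of $V$ indexed by $\mathcal S$. No index is drawn more than $r$ times, and $1/q_i\le n(k+3)\le4n^2$. The sum is therefore at most $4n^2r\,Y^\T Y$, and we conclude that
\[
\alpha I\preceq Y^\T Y\preceq I .
\]

\emph{The reduced problem.} The principal submatrices of $P$ and $V\Lambda V^\T$ on $\mathcal S$ are $F_0=YY^\T$ and $F_1=Y\Lambda Y^\T$. The matrix $U=Y(Y^\T Y)^{-1/2}$ has orthonormal columns. Because the nonzero eigenvalues of $F_0$ are at least $\alpha$, we have $Z=\phi(F_0)=U(Y^\T Y)^{-1/2}U^\T$, and hence $ZY=U$. Consequently
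\begin{equation}\label{eq:reduced}
F=Z(F_1+3F_0)Z=U(\Lambda+3I)U^\T,\qquad(VY^\T)ZU=V .
\end{equation}
Here $VY^\T$ consists of the columns of $P$ indexed by $\mathcal S$. The $k$ largest eigenvalues of $F$ are the numbers $\mu_{j+i}+3$. They are separated by at least $g$ from one another and from the remaining eigenvalues, which are zero. Thus Steps~4 and~5 return $\Lambda$ and $V$, up to the signs of the columns, when their data and arithmetic are exact.

\emph{Errors.} Call a quantity \emph{negligible} if it is at most $n^c\zeta/g$, where $c$ is a constant independent of $p$. By~\eqref{eq:proj}, the errors in $\hat F_0$, $\hat F_1$, and $\hat P$ are negligible. If the nearly unitary matrix of Proposition~\ref{prop:dense} is replaced by its polar factor, the computed diagonalization becomes the exact diagonalization of a Hermitian matrix at negligible distance from the input.

The function $\phi$ has Lipschitz constant $\alpha^{-3/2}$. It has the same constant as a function of a Hermitian matrix in the Frobenius norm. The errors in $\hat Z$ and $\hat F$ are therefore negligible. By Weyl's inequality so are the errors in the eigenvalues. Because of the separation $g$, the theorem of Davis and Kahan (1970) shows that each computed eigenvector is at negligible distance from a column of $U$ multiplied by a number of modulus one. Its largest entry has modulus at least $1/(2\sqrt n)$, so after the normalization of Step~5 that number is at negligible distance from $\pm1$. Changing the signs of the columns of $V$ if necessary, we conclude from~\eqref{eq:reduced} that $\|X-V\|$ is negligible.

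For $p$ a large enough multiple of $L$ we thus have $\|X-V\|\le\epsilon/8$ and $\|\hat\Lambda-\Lambda\|\le\epsilon/8$. Part~(a) of Problem~\ref{prob} follows from $|\mu_i-\lambda_i|\le\|D\|$, and $\|X^\T X-I\|\le\epsilon$ follows from $V^\T V=I$. The residual is
\[
AX-X\hat\Lambda=A(X-V)-DV+V(\Lambda-\hat\Lambda)+(V-X)\hat\Lambda,
\]
whose norm is at most $5\epsilon/8$. The total failure probability is at most $3\cdot2^{-2L}\le1/n$.

\emph{Cost.} Steps~1 and~3 compute $O(L)$ diagonals, at a cost of $\Ot(mn)$. Because $|\mathcal S|=\Ot(k)$, Step~4 costs $\Ot(mn+nk^{\omega-1})$ for the submatrices and $\Ot(k^\omega)$ for the dense computations. In Step~5 the columns cost $\Ot\bigl(mn+n(nk)^{(\omega-1)/2}\bigr)$. The final product costs $\Ot(nk^{\omega-1})$, which is no larger because $k\le\sqrt{nk}$. Theorem~\ref{th:inverse} is used $\Ot(1)$ times in all, which gives the number of products with $A$.
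\end{proof}

\begin{corollary}\label{cor:range}
The eigenvalues in Problem~\ref{prob} can be computed in $\Ot(mn)$ bit operations if $k\le m^{1/(\omega-1)}$, and the eigenvectors if $k\le m^{2/(\omega-1)}/n$. In particular, for every $m\ge n$ and every fixed $\iota>0$, the bound $\Ot(mn)$ holds in the following ranges.
\[
\begin{array}{l|cc}
 &\text{eigenvalues}&\text{eigenvectors}\\ \hline
\omega=3 & k\le n^{1/2} & k=\Ot(1)\\
\omega=2.372 & k\le n^{0.728} & k\le n^{0.457}\\
\omega\text{ close to }9/4 & k\le n^{4/5-\iota} & k\le n^{3/5-\iota}
\end{array}
\]
The last column also gives the number of right hand sides that Theorem~\ref{th:inverse} handles in $\Ot(mn)$ bit operations.
\end{corollary}

\section{Application to principal subspaces}\label{sec:appl}

Let $N=\diag(\nu_1,\dots,\nu_k)$ with $\nu_1\ge\dots\ge\nu_k\ge0$. The maximum of the generalized Rayleigh quotient $\tr X^\T\!AXN$ over matrices with orthonormal columns is $\sum_i\nu_i\lambda_i$.

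\begin{corollary}
Let $X$ be the matrix computed by Algorithm~\ref{al:eig} with $j=0$. With probability at least $1-1/n$, it lies within $\epsilon$ of the Stiefel manifold and
\[
\Bigl|\tr X^\T\!AXN-\sum_i\nu_i\lambda_i\Bigr|\le5\epsilon\tr N
\]
for every such $N$. If in addition $\lambda_k-\lambda_{k+1}\ge2\epsilon$, and $P_k$ is the projector onto the principal invariant subspace of $A$ of dimension $k$, then
\[
\|(I-P_k)X\|\le\frac{2\epsilon}{\lambda_k-\lambda_{k+1}} .
\]
\end{corollary}

\begin{proof}
The singular values of $X$ lie within $\epsilon$ of $1$, which gives the first assertion. For the $i$th column $x_i$ of $X$,
\[
x_i^\T\!Ax_i-\lambda_i=x_i^\T(Ax_i-\hat\lambda_ix_i)+\hat\lambda_i(\|x_i\|^2-1)+(\hat\lambda_i-\lambda_i).
\]
The three terms are bounded by $2\epsilon$, $2\epsilon$, and $\epsilon$. Under the gap hypothesis, every $\hat\lambda_i$ exceeds $\lambda_{k+1}$ by at least $(\lambda_k-\lambda_{k+1})/2$. The last assertion is then the $\sin\Theta$ theorem of Davis and Kahan.
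\end{proof}

The cost of finding the subspace itself thus depends on its spectral gap only through a power of a logarithm. It does not depend on the gaps among the $k$ largest eigenvalues at all.

\begin{example}[Covariance matrices]
Let $A=WW^\T$, where $W$ is a short data matrix with $n$ rows, $m$ nonzero entries, and norm at most one. Then $A$ has cost $m$, although it may be dense. Algorithm~\ref{al:eig} with accuracy $\epsilon^2$ gives any $k$ consecutive singular values of $W$ to within $\epsilon$, including the smallest ones. All products with $W$ are exact, so the squaring of the data only multiplies the word length by a constant. The theorem also applies, with $m=\Ot(n)$, to the multilevel Toeplitz covariance matrix of a stationary field on a grid of fixed dimension.
\end{example}

\begin{remark}
In the last of Smith's tracking experiments the principal subspace jumps to an orthogonal one. The old maximum becomes a saddle point, and the iterates leave it only through rounding errors. Theorem~\ref{th:main} bounds the work needed to recover the subspace after any such jump, whatever the new spectrum may be.
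\end{remark}

\section{Conclusions}

In exact arithmetic, the conjugate gradient and Lanczos methods finish after $n$ matrix-vector products regardless of conditioning. Kelner showed that this bound survives in the bit model for one linear system. It has been shown here that it also survives for polynomially many linear systems, eigenvalues, and eigenvectors at once. The cost of one pair of exact solutions is shared among all of them, because a random Toeplitz perturbation gives the inverse rank one modulo the integers.

The result falls short of a complete diagonalization in $\Ot(mn)$ bit operations, which remains open. Each part of the spectrum needs its own shifts, and each shift needs its own preparation. The range of $k$ is also smaller for eigenvectors than for eigenvalues. It would be interesting to know whether the bound $\Ot(mn+nk^{\omega-1})$ holds for both.

The algorithm is not offered as a practical competitor to iterations on the Stiefel manifold, and no numerical experiments are reported. It stores $\Ot(n^2)$ bits, its logarithmic factors are large, and its gain for eigenvectors depends on fast matrix multiplication. It also needs exact products with a fixed short matrix, and it makes no use of a good initial subspace. A method that kept the present worst-case bound while profiting from such a subspace would be of real interest for adaptive filtering.

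\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt\everypar{\hangindent=1.5em}

Abbott, J., M. Bronstein, and T. Mulders. 1999. Fast deterministic computation of determinants of dense matrices. In \emph{Proc.\ ISSAC}.

Absil, P.-A., R. Mahony, and R. Sepulchre. 2008. \emph{Optimization Algorithms on Matrix Manifolds}. Princeton University Press.

Alman, J., R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, and R. Zhou. 2025. More asymmetry yields faster matrix multiplication. In \emph{Proc.\ SODA}.

Banks, J., J. Garza-Vargas, A. Kulkarni, and N. Srivastava. 2023. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. \emph{Found.\ Comput.\ Math.} 23. arXiv:1912.08805.

Braverman, M., E. Hazan, M. Simchowitz, and B. Woodworth. 2020. The gradient complexity of linear regression. In \emph{Proc.\ COLT}.

Combes, J.-M., F. Germinet, and A. Klein. 2009. Generalized eigenvalue-counting estimates for the Anderson model. \emph{J. Stat.\ Phys.} 135. arXiv:0804.3202.

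Davis, C., and W. M. Kahan. 1970. The rotation of eigenvectors by a perturbation. III. \emph{SIAM J. Numer.\ Anal.} 7.

Dixon, J. D. 1982. Exact solution of linear equations using $p$-adic expansions. \emph{Numer.\ Math.} 40.

Drineas, P., M. W. Mahoney, and S. Muthukrishnan. 2006. Sampling algorithms for $\ell_2$ regression and applications. In \emph{Proc.\ SODA}.

Eberly, W., M. Giesbrecht, P. Giorgi, A. Storjohann, and G. Villard. 2007. Faster inversion and other black box matrix computations using efficient block projections. In \emph{Proc.\ ISSAC}.

Eberly, W., M. Giesbrecht, and G. Villard. 2000. On computing the determinant and Smith form of an integer matrix. In \emph{Proc.\ FOCS}.

Edelman, A., T. A. Arias, and S. T. Smith. 1998. The geometry of algorithms with orthogonality constraints. \emph{SIAM J. Matrix Anal.\ Appl.} 20.

von zur Gathen, J., and J. Gerhard. 2013. \emph{Modern Computer Algebra}. 3d ed. Cambridge University Press.

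Graf, G. M., and A. Vaghi. 2007. A remark on the estimate of a determinant by Minami. \emph{Lett.\ Math.\ Phys.} 79.

Greenbaum, A. 1989. Behavior of slightly perturbed Lanczos and conjugate-gradient recurrences. \emph{Linear Algebra Appl.} 113.

Kaltofen, E., and B. D. Saunders. 1991. On Wiedemann's method of solving sparse linear systems. In \emph{Proc.\ AAECC-9}.

Kelner, J. A. 2026. Solving linear systems in $\widetilde O(mn\log\frac\kappa\epsilon)$ bit operations. arXiv:2609.38101.

Minami, N. 1996. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. \emph{Comm.\ Math.\ Phys.} 177.

Musco, C., and C. Musco. 2015. Randomized block Krylov methods for stronger and faster approximate singular value decomposition. In \emph{Proc.\ NeurIPS}.

Nie, Z. 2022. Matrix anti-concentration inequalities with applications. In \emph{Proc.\ STOC}.

OpenAI. 2026. An upper bound of $9/4$ for the matrix multiplication exponent. Preprint, github.com/openai/math.

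Parlett, B. N., and D. S. Scott. 1979. The Lanczos algorithm with selective orthogonalization. \emph{Math.\ Comp.} 33.

Paterson, M. S., and L. J. Stockmeyer. 1973. On the number of nonscalar multiplications necessary to evaluate polynomials. \emph{SIAM J. Comput.} 2.

Peng, R., and S. Vempala. 2021. Solving sparse linear systems faster than matrix multiplication. In \emph{Proc.\ SODA}.

Polizzi, E. 2009. Density-matrix-based algorithm for solving eigenvalue problems. \emph{Phys.\ Rev.\ B} 79.

Sakurai, T., and H. Sugiura. 2003. A projection method for generalized eigenvalue problems using numerical integration. \emph{J. Comput.\ Appl.\ Math.} 159.

Sch\"onhage, A. 1981. Partial and total matrix multiplication. \emph{SIAM J. Comput.} 10.

Shah, R. 2025. Fast Hermitian diagonalization with nearly optimal precision. arXiv:2408.09880.

Smith, S. T. 1993. \emph{Geometric Optimization Methods for Adaptive Filtering}. Ph.D. thesis, Harvard University. arXiv:1305.1886.

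Sobczyk, A., M. Mladenovi\'c, and M. Luisier. 2024. Invariant subspaces and PCA in nearly matrix multiplication time. In \emph{Proc.\ NeurIPS}.

Stenger, F. 1993. \emph{Numerical Methods Based on Sinc and Analytic Functions}. Springer.

Storjohann, A. 2015. On the complexity of inverting integer and polynomial matrices. \emph{Comput.\ Complexity} 24.

Tropp, J. A. 2012. User-friendly tail bounds for sums of random matrices. \emph{Found.\ Comput.\ Math.} 12.

Wang, X., and V. Y. Pan. 2003. Acceleration of Euclidean algorithm and rational number reconstruction. \emph{SIAM J. Comput.} 32.

\endgroup
\end{document}
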